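\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Rev}{\mathrm{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Pin}{\mathsf{Pin}}
\newcommand{\Probe}{\mathsf{Probe}}
\newcommand{\Anchor}{\mathsf{Anchor}}
\newcommand{\Declare}{\mathsf{Declare}}
\newcommand{\Play}{\mathsf{Play}}

\title{Optimal Deterministic Auctions Cannot Be Learned from Samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no number of samples suffices to learn a near-optimal deterministic dominant-strategy auction. This holds for two additive bidders, a fixed number of items, and independent values in $[0,1]$. We construct a family of product distributions that differ only by a translation of one marginal, such that no truthful auction comes within a fixed constant of the optimal revenue on two of them, however close they are. Every learner therefore loses a constant, almost surely and at every sample size, on almost every member of the family. The result extends to universally truthful randomized auctions. In contrast, polynomially many samples are known to suffice with one bidder, with one item, or with approximate truthfulness. The proof rests on a robust argument, in the spirit of Roberts' theorem, that forces the auction's prices to equal the unknown translation exactly.
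\end{abstract}

\section{Introduction}

A seller has $k$ items and faces $n$ additive bidders. The values $v_{ij}\in[0,1]$ are independent across bidders and items, and $D$ is their joint distribution. A deterministic \emph{auction} is a Borel map from bids in $[0,1]^{nk}$ to disjoint bundles and non-negative payments. It is \emph{truthful} if, whatever the others bid, bidding her values maximizes a bidder's utility and makes it non-negative. Let $H$ be the class of all such auctions, let $\Rev_D(h)$ be the expected revenue of $h$, and put
\[
\OPT(D)=\sup_{h\in H}\Rev_D(h).
\]

A \emph{learner} is a measurable rule that maps a sample $S$ of $m$ independent draws from $D$, together with a random seed, to an auction $h_S\in H$. Its computation is unrestricted. Because of the seed, this also covers learners that output universally truthful auctions, that is, distributions over $H$.

\begin{defn}[Sample Complexity]
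The sample complexity $m_{n,k}(\epsilon)$ is the least $m$ for which some learner guarantees
\[
\E\left[\Rev_D(h_S)\right]\geq \OPT(D)-\epsilon
\]
for every product distribution $D$ on $[0,1]^{nk}$. It is infinite if there is no such $m$.
\end{defn}

The literature asks how fast this quantity grows. We show that it need not be finite. There are absolute constants $k_0$ and $\epsilon_0>0$ such that
\begin{equation}\label{eq:infinite}
m_{n,k}(\epsilon)=\infty\qquad\text{for all } n\geq 2,\ k\geq k_0 \text{ and } \epsilon<\epsilon_0 .
\end{equation}
Theorem~\ref{thm:main} says more. It gives distributions $D_\theta$, $\theta\in[0,1]$, that differ only by a translation of one marginal, such that each truthful auction is near-optimal for at most one $\theta$. For every learner and almost every $\theta$, with probability one,
\[
\Rev_{D_\theta}(h_S)\leq\OPT(D_\theta)-\epsilon_0\qquad\text{for every sample size } m.
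\]
So even consistency fails. Revenue is at most $k_0$, so the loss is also a constant multiplicative factor.

The proof has two parts. Section~\ref{sec:spec} builds a finite list of requirements on the choices of two bidders. The requirements force prices to be exactly affine in the opponent's values, even if the seller abandons a small fraction of types. The two bidders' affine rules are mutually consistent on a Cantor set, but only when they are aligned with it exactly. Section~\ref{sec:auctions} shows that revenue maximization with independent additive values can enforce any list of requirements of this kind, without adding bidders.

The constants $k_0$ and $1/\epsilon_0$ are very large, and we do not optimize them. We make no claim about lotteries that are truthful only in expectation.

\paragraph{Related work.}
For one item, Myerson's optimal auction \cite{Myerson} can be taken to be deterministic. Cole and Roughgarden \cite{CR} began the study of its sample complexity. After \cite{MR15,DHP,Syrgkanis}, the question was settled up to logarithmic factors in \cite{GHZ}. Learning curves for a fixed distribution are studied in \cite{HKMV}. For one bidder and any fixed number of items, discounting and rounding the bundle prices gives a finite near-optimal class (an argument of Nisan, see \cite{BBHM}). The condition $n\geq2$ in \eqref{eq:infinite} is therefore sharp.

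With several items, Syrgkanis \cite{Syrgkanis}, Morgenstern and Roughgarden \cite{MR16}, and Cai and Daskalakis \cite{CD} learn simple auctions that achieve constant-factor approximations. Dughmi, Han and Nisan \cite{DHN} prove a lower bound exponential in $k$ for one bidder with correlated values. The closest work to ours is by Gonczarowski and Weinberg \cite{GW}. They learn near-optimal auctions for independent values from polynomially many samples, but with several bidders and items their auctions are only approximately truthful. They ask whether this relaxation can be removed, and the same obstacle is pointed out in \cite{GHTZ}. Brustle, Cai and Daskalakis \cite{BCD} prove that optimal Bayesian incentive compatible revenue is continuous in the distribution.

The idea that incentive constraints force affine prices comes from Roberts \cite{Roberts}. We cannot apply his theorem, since we need a conclusion that survives the deletion of types. Lemma~\ref{lem:linear} is an approximate linearity test of a standard kind \cite{Hyers,BLR,EKR}, and we prove the form that we need. Lemma~\ref{lem:free} uses equal-revenue distributions and conditions on all values but one, as in Hart and Nisan \cite{HN}.

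\section{Unlearnable Prices via a Rigid Specification}\label{sec:spec}

We begin with a model that has no revenue in it. Each of two bidders picks an outcome at prices set by the other's type, and the two picks must obey a table.

\begin{defn}[Specification]
A specification has a finite outcome set $O$. Bidder $i\in\{1,2\}$ has independent bounded random values $\xi(o)$, $o\in O$, and a finite set of \emph{labels}. Each label $\ell$ has a bonus vector $t_\ell\in\mathbb{R}^O$. A \emph{type} is a pair $(\ell,\xi)$, and its \emph{worth} for $o$ is $\xi(o)+t_\ell(o)$. For each pair of labels, a \emph{table} lists the permitted pairs in $O\times O$.
\end{defn}

\begin{defn}[Solution]
An $\eta$-solution consists of Borel sets $G_1,G_2$ of \emph{good} types and Borel price functions $P_i:G_{3-i}\to\mathbb{R}^O$ such that:
\begin{enumerate}
\item for each bidder and each label, a random type with that label is good with probability at least $1-\eta$;
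\item for every pair in $G_1\times G_2$ there is a permitted pair $(o_1,o_2)$ in which $o_i$ maximizes bidder $i$'s worth minus price.
\end{enumerate}
We say that bidder $i$ \emph{picks} $o_i$. A solution is \emph{exact} if all types in the support are good.
\end{defn}

Our specification uses a Cantor set. Let $\mu$ be the law of $\sum_{t\geq1}s_t5^{-t}$, where the digits $s_t=\pm\frac12$ are independent and uniform. Its support $C$ lies in $[-\frac18,\frac18]$ and contains both endpoints. Call a number \emph{balanced} if it has a base-$5$ expansion with digits in $\{-1,0,1\}$, and \emph{terminating} if it has such an expansion with finitely many non-zero digits. All numbers in $C+C$ are balanced. Define
\[
\phi_1(z)=z_1-2z_2,\qquad \phi_2(z)=z_1-3z_2 .
\]
These forms never disagree in sign on balanced pairs, but any offset makes them disagree.

\begin{lemma}\label{lem:digits}
(a) If $z_1,z_2$ are balanced, then $\phi_1(z)\phi_2(z)\geq0$.
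(b) For every non-zero $c\in\mathbb{R}^2$ there are terminating $z_1,z_2$ with $(\phi_1(z)-c_1)(\phi_2(z)-c_2)<0$.
\end{lemma}

\begin{proof}
(a) Scale so that the first non-zero pair of digits $(d,d')$ is in the units position. Then $d-2d'$ and $d-3d'$ are non-zero integers of the same sign. The later digits change $\phi_1$ by at most $3/4$ and $\phi_2$ by at most $1$.

(b) If $c_1=0$, take $z=(\pm5^{-t},0)$, with the sign of $c_2$ and $t$ large. Otherwise, by negating and scaling by a power of $5$, assume $1<c_1\leq5$. Choose $z,z'$ as follows, where $\phi=(\phi_1,\phi_2)$:
\[
\begin{array}{c|cc|cc}
 & z & \phi(z) & z' & \phi(z')\\ \hline
1<c_1\leq 2 & (-1,-1) & (1,2) & (21/5,\,1) & (11/5,\,6/5)\\
2<c_1\leq 5 & (-6,-4) & (2,6) & (26/5,\,0) & (26/5,\,26/5)
\end{array}
\]
In both rows $\phi_1(z)<c_1<\phi_1(z')$ and $\phi_2(z)>\phi_2(z')$. If $\phi_2(z)>c_2$ then $z$ works, and otherwise $z'$ does.
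\end{proof}

\paragraph{The specification.}
Fix an integer $L\geq100$. The outcomes are $0$ and $a_j,b_j,c_j$ for $j=1,2$. \emph{Block} $j$ is $\{0,a_j,b_j,c_j\}$. Its five \emph{edges} are
\[
(b_j,0),\quad (c_j,0),\quad (b_j,a_j),\quad (c_j,a_j),\quad (b_j,c_j).
\]
They form two \emph{triangles}, $\{0,b_j,c_j\}$ and $\{a_j,b_j,c_j\}$.

Bidder $i$ has weight $\alpha_i(o)=i+1$ for $o\in\{a_2,b_2,c_2\}$ and $\alpha_i(o)=1$ otherwise. Her values are $\xi(o)=\alpha_i(o)x_o$. Here $x_0=0$, $x_{a_j}\sim\mu$, and $x_{b_j},x_{c_j}$ are uniform on $[-2L,-L]$, all independently. Write $x_a=(x_{a_1},x_{a_2})$, so that $\xi(a_1)-\xi(a_2)=\phi_i(x_a)$. Bidder $i$ has the following labels. Bonuses that are not mentioned are zero.
\begin{itemize}
\item $\Test(\tau)$, for $\tau\in\{(0,0),(1,0),(0,1)\}$, has bonus $\alpha_i(a_j)\tau_j$ on $a_j$. The \emph{position} $y$ of such a type is $x$ with $x_a$ replaced by $x_a+\tau$. Its worth for $o$ is thus $\alpha_i(o)y_o$. Types labeled $\Test(0,0)$ are \emph{neutral}.
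\item $\Pin(o)$, for $o\in O$, has bonus $100L$ on $o$.
\item $\Probe(e,\beta)$, for an edge $e=(o,o')$ and an integer $|\beta|\leq200L$, has bonus $300L+\beta$ on $o$ and $300L$ on $o'$.
\item $\Anchor(\tau,\pm)$ has bonus $-\phi_i(\tau)\pm\rho_i$ on $a_1$, where $\rho_i$ is the maximum of $\phi_i$ on $[-\frac14,\frac14]^2$.
\end{itemize}
The table has four rules. Each applies with the bidders in either order, and everything else is permitted.
\begin{enumerate}
\item[(R1)] Two neutral types pick the same outcome, and it is $a_1$ or $a_2$.
\item[(R2)] Against a test type, $\Pin(o)$ picks $o$.
\item[(R3)] A test type and a $\Probe(e,\beta)$ type pick the same endpoint of $e$.
\item[(R4)] Against $\Test(\tau)$, $\Anchor(\tau,+)$ picks $a_1$ and $\Anchor(\tau,-)$ picks $a_2$.
\end{enumerate}
Call this specification $\Sigma_0$. Let $\Sigma_\theta$ be obtained by adding $\theta$ to bidder 1's value for $a_1$. Solutions of $\Sigma_0$ and $\Sigma_\theta$ correspond to each other: translate bidder 1's types and add $\theta$ to her price for $a_1$.

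\begin{lemma}\label{lem:exact}
$\Sigma_0$ has an exact solution with bounded prices.
\end{lemma}

\begin{proof}
Against a test type at position $y$, charge bidder $i$ the price $-\alpha_i(o)y_o$ for $o\neq0$, and $L$ for outcome $0$. Before bonuses, her utilities lie in $[-12L,4]$. They are at least $-1$ on $a_1,a_2$ and at most $-L$ elsewhere. Hence $\Pin(o)$ picks $o$, a probe picks an endpoint of its edge, and neutral and anchor types pick $a_1$ or $a_2$.

Before bonuses, the advantage of $a_1$ over $a_2$ is $\phi_i(x_a+y_a)$. With suitable tie-breaking, this gives (R4) by the definition of $\rho_i$, and (R1) by Lemma~\ref{lem:digits}(a).

A probe on $e=(o,o')$ weakly prefers $o$ exactly when $y_o-y_{o'}$ is at least a threshold determined by the probe's type. Against this probe, price $o$ and $o'$ so that test types have the same threshold, and price the other outcomes prohibitively. This gives (R3). Against the remaining labels use zero prices.
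\end{proof}

We now show that the price of $a_1$ relative to $a_2$ is forced. In the rest of this section, $O(\cdot)$ hides only absolute constants.

\begin{lemma}\label{lem:linear}
Let $\delta\geq0$, and let $\kappa>0$ be below a small absolute constant. Suppose bounded Borel functions satisfy $|f_1(x)-f_2(y)-f_3(x-y)|\leq\delta$ on $[0,1]^2$, outside a set of measure $\kappa$. Then there are $\lambda,c_1,c_2$ such that $|f_j(x)-\lambda x-c_j|=O(\delta)$ for $j=1,2$, outside a subset of $[0,1]$ of measure $O(\kappa)$.
\end{lemma}

\begin{proof}
Fix $d\in[0,\frac12]$ and write $\partial_df(x)=f(x+d)-f(x)$. Comparing $(x,y)$ with $(x+d,y+d)$ gives $|\partial_df_1(x)-\partial_df_2(y)|\leq2\delta$ on $[0,1-d]^2$, outside a set of measure $2\kappa$. By Fubini, there is a non-exceptional point $(x_0,y_0)$ whose row and column each have exceptional measure $O(\kappa)$. Put $\chi(d)=\partial_df_1(x_0)$. Then $\partial_df_1$ and $\partial_df_2$ are within $4\delta$ of $\chi(d)$, outside measure $O(\kappa)$.

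Let $d+d'\leq\frac12$. Evaluating $\partial_{d+d'}f_1(x)=\partial_df_1(x)+\partial_{d'}f_1(x+d)$ at a point where no term is exceptional gives
\[
|\chi(d+d')-\chi(d)-\chi(d')|\leq12\delta .
\]
Put $\lambda=2\chi(\frac12)$, $\psi(d)=\chi(d)-\lambda d$ and $M=\sup|\psi|<\infty$. For $d\leq\frac14$, doubling gives $|\psi(d)|\leq M/2+6\delta$. For $d\geq\frac14$ we have $|\psi(d)|\leq|\psi(\frac12-d)|+12\delta$. Hence $M\leq36\delta$.

It follows that $f_j(x)-\lambda x$ and $f_j(x')-\lambda x'$ differ by $O(\delta)$ whenever $|x-x'|\leq\frac12$, outside a set of pairs of measure $O(\kappa)$. By Fubini, on each of $[0,\frac12]$, $[\frac14,\frac34]$ and $[\frac12,1]$, the function $f_j(x)-\lambda x$ is within $O(\delta)$ of a constant outside measure $O(\kappa)$. The intervals overlap, so the three constants agree up to $O(\delta)$.
\end{proof}

The next lemma is the main step. Probes measure price differences, but a solution may delete the probes in many tiny intervals and place its prices inside them. We show that this cannot happen often, at any scale.

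\begin{lemma}\label{lem:affine}
For every $\zeta\in(0,\frac12)$ there are $L$ and $\eta>0$ with the following property. In every $\eta$-solution of $\Sigma_0$, for each bidder $i$, there is an affine function $E_i:\mathbb{R}^2\to\mathbb{R}$, with all three coefficients at most $\zeta$ in absolute value, such that with probability at least $1-\zeta$ a neutral opponent is good and sets prices with
\begin{equation}\label{eq:affine}
P_i(a_2)-P_i(a_1)=\phi_i(y_a)+E_i(y_a).
\end{equation}
Here $y$ is the opponent's position.
\end{lemma}

\begin{proof}
Choose $\kappa$ small in terms of $\zeta$, then $L\geq\kappa^{-2}$, and then $\eta$ small in terms of both. Fix $i$ and write $P=P_i$. Probabilities refer to a test type of the opponent, with $\tau$ uniform. For an edge $e=(o,o')$ put
\[
s_e=y_o-y_{o'},\qquad \pi_e=P(o')-P(o).
\]
Each $s_e$ has density at most $1/L$. Since every pin label has a good type, (R2) implies that all price differences are at most $107L$ at good test types.

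\emph{Step 1: $s_e$ determines $\pi_e$ up to a gap.}
The \emph{threshold} $\vartheta$ of a probe on $e$ is its worth for $o'$ minus its worth for $o$. By (R3), a good probe picks $o$ if $\pi_e>\vartheta$, and $o'$ if $\pi_e<\vartheta$. Let $Z_e$ be the closure of the set of thresholds of good probes on $e$. A \emph{gap} is a component of $\mathbb{R}\setminus Z_e$ whose closure meets $[-107L,107L]$.

The variable $\xi(o')-\xi(o)$ has density at least $1/(6L)$ on some unit interval inside $[-7L,7L]$. The translates of this interval by the offsets $\beta$ cover $[-108L,108L]$. Hence the gaps have total length at most some $\delta_0=O(L^2\eta)$. For a good test type, let $\gamma_e$ be the length of the longest gap whose closure contains $\pi_e$, or zero if there is none.

Take two good test types with $s_e<s'_e$, and a good probe with $\vartheta<\pi_e$. By (R3) the first test type picks $o$ against this probe. The second faces the same prices, so it strictly prefers $o$ to $o'$. The probe must then pick $o$ against it as well, which gives $\pi'_e\geq\vartheta$.

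Call $s$ exceptional if two good test types with $s_e=s$ have prices $\pi_e<\vartheta<\tilde\pi_e$ for some good threshold $\vartheta$. By the previous paragraph, the intervals $(\pi_e,\vartheta)$ belonging to distinct exceptional values are disjoint. There are thus only countably many exceptional values, and we remove the corresponding null set from the good types. Now any two good test types satisfy
\begin{equation}\label{eq:fiber}
s_e=s'_e\quad\Longrightarrow\quad|\pi_e-\pi'_e|\leq\min(\gamma_e,\gamma'_e).
\end{equation}
Let $\mathcal{G}_\delta$ be the set of good test types with $\gamma_e\leq\delta$ on all edges. Call $\delta\in[0,\delta_0]$ \emph{admissible} if $\Pr[\mathcal{G}_\delta]\geq1-\kappa$. Then $\delta_0$ is admissible.

\emph{Step 2: for admissible $\delta$, prices are affine up to $O(\delta)$.}
Let $f_e(s)$ be a bounded Borel version of $\E[\pi_e\mid s_e=s,\ \mathcal{G}_\delta]$. By \eqref{eq:fiber}, $|\pi_e-f_e(s_e)|\leq\delta$ almost surely on $\mathcal{G}_\delta$. In a triangle $\{o,b_j,c_j\}$ we have
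\[
\pi_{(b_j,o)}-\pi_{(c_j,o)}=\pi_{(b_j,c_j)},\qquad s_{(b_j,o)}-s_{(c_j,o)}=s_{(b_j,c_j)} .
\]
The law of $(s_{(b_j,o)},s_{(c_j,o)})$ is within total variation $O(1/L)=O(\kappa^2)$ of the uniform law on $[-2L,-L]^2$. Apply Lemma~\ref{lem:linear} after rescaling this square. With probability $1-O(\kappa)$, the three $\pi_e$ of the triangle are within $O(\delta)$ of affine functions of $s_e$ that have a common slope.

The two triangles of a block share an edge, so their slopes differ by $O(\delta/L)$. Consequently there are numbers $\lambda_1,\lambda_2$ and $\nu_o$, and a set $\mathcal{H}\subseteq\mathcal{G}_\delta$ of probability $1-O(\kappa)$, on which
\begin{equation}\label{eq:approx}
P(0)-P(o)=\lambda_jy_o+\nu_o\pm O(\delta)\qquad\text{for } o\in\{a_j,b_j,c_j\},\ j=1,2.
\end{equation}
Define $E(z)=\lambda_1z_1-\lambda_2z_2+\nu_{a_1}-\nu_{a_2}-\phi_i(z)$. On $\mathcal{H}$, equation \eqref{eq:affine} holds for $E$ up to $O(\delta)$.

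\emph{Step 3: $E$ is small.}
Fix $\tau$. Every neighborhood of the corner of $C^2$ that minimizes $\phi_i$ has positive measure. Since $\kappa$ is small in terms of $\zeta$, we can find a good $\Anchor(\tau,+)$ type $x$ and a $\Test(\tau)$ type $y$ in $\mathcal{H}$ with
\[
\phi_i(x_a+y_a-\tau)+\rho_i\leq\zeta/200 .
\]
The anchor picks $a_1$, so $E(y_a)\geq-\zeta/200-O(\delta)\geq-\zeta/100$. In the same way, $\Anchor(\tau,-)$ gives a point of the square $\tau+[-\frac18,\frac18]^2$ at which $E\leq\zeta/100$. So each of the three squares contains a point at which $|E|\leq\zeta/100$.

Subtract the point in the first square from the other two. The results are within $\frac14$ of $(1,0)$ and $(0,1)$ in each coordinate. Hence the linear coefficients of $E$ are at most $\zeta/25$ in absolute value, and so is its constant term. In particular $\lambda_1,\lambda_2\geq\frac12$.

\emph{Step 4: if $\delta>0$ is admissible, so is $\delta/2$.}
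For an edge $e=(o,o')$ of block $j$, let $\hat\pi_e=\lambda_js_e+\nu_o-\nu_{o'}$, with $\nu_0=0$. Let $N_e$ be the set of $s$ with $\Pr[\mathcal{H}\mid s_e=s]=0$. Then $\Pr[s_e\in N_e]=O(\kappa)$. Almost every good type with $s_e\notin N_e$ has the same $s_e$ as some type in $\mathcal{H}$. By \eqref{eq:fiber} and \eqref{eq:approx}, it satisfies $|\pi_e-\hat\pi_e|=O(\delta)$. If this bound holds on two edges of a triangle, then it holds on the third, with a larger constant.

We bound the probability that two edges of one triangle both have $s_e\in N_e$. At a cost of $O(\kappa^2)$, use the uniform law and rescale to the unit square. Two of the three variables $s_e$ are then uniform, and their sets $N_e$ have length $O(\kappa)$. The third has a triangular density, so its set has length $O(\sqrt\kappa)$ within its support. Any two of the variables have joint density at most one. The probability is therefore $O(\kappa^{3/2})$.

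Thus, with probability $1-\eta-O(\kappa^{3/2})$, the type is good and $|\pi_e-\hat\pi_e|=O(\delta)$ on all edges. If such a type has $\gamma_e>\delta/2$, then $\hat\pi_e$ lies within $O(\delta)$ of a gap longer than $\delta/2$. These enlarged gaps have total length $O(\delta_0)$, and $\hat\pi_e$ has density at most $2/L$. Hence
\[
\Pr[\mathcal{G}_{\delta/2}]\geq1-\eta-O(\kappa^{3/2})-O(\delta_0)\geq1-\kappa .
\]

By induction every $2^{-t}\delta_0$ is admissible, and by continuity of measure so is $0$. Steps 2 and 3 with $\delta=0$ prove the lemma.
\end{proof}

\begin{theorem}[Rigidity]\label{thm:rigid}
There are $L$ and $\eta_0>0$ such that:
\begin{enumerate}
\item every $\Sigma_\theta$, $\theta\in[0,1]$, has an exact solution, with prices bounded uniformly in $\theta$;
\item for $\theta\neq\theta'$, the specification whose value distribution is the equal mixture of those of $\Sigma_\theta$ and $\Sigma_{\theta'}$ has no $\eta_0$-solution.
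\end{enumerate}
\end{theorem}

\begin{proof}
The first part follows from Lemma~\ref{lem:exact}. For the second, we first show that if $\zeta$ is a small enough absolute constant, then $E_1$ and $E_2$ in Lemma~\ref{lem:affine} vanish identically.

By Lemma~\ref{lem:digits}(b) and compactness, there are $\sigma>0$ and an integer $d$ with the following property. Whenever $\frac15\leq\|c\|_\infty\leq1$, some balanced pair $z$, using only the powers $5^{-d},\ldots,5^d$, makes $\phi_1(z)+c_1$ and $\phi_2(z)+c_2$ opposite in sign and at least $\sigma$ in absolute value. Fix a positive integer $g$ with $2\cdot5^{-g}<\sigma$.

Let $F(y)=(E_1(y),E_2(-y))$. Let $M\leq2\zeta$ be the maximum of $\|F\|_\infty$ on $[-\frac18,\frac18]^2$. It is attained at a corner $y^*\in C^2$, and $F$ is $8M$-Lipschitz in the sup norm. Suppose $M>0$. Choose $t$ with $5^{-t-1}<M\leq5^{-t}$, and take $z$ as above for $c=5^tF(y^*)$. For small $\zeta$ we have $t-d>g$.

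Let $Y$ be the set of $y\in C^2$ that agree with $y^*$ in the first $g$ digits and that, wherever $5^{-t}z$ has a non-zero digit, have a digit of the same sign. Its measure is at least $4^{-(g+2d+1)}$. On $Y$, the map
\[
y\mapsto x=5^{-t}z-y
\]
keeps the digits where $5^{-t}z$ is non-zero and flips all others. So it maps $Y$ into $C^2$ and preserves measure. If $2\zeta<4^{-(g+2d+1)}$, a union bound gives $y\in Y$ and good neutral types of bidders 1 and 2, with Cantor coordinates $x$ and $y$, for which \eqref{eq:affine} holds on both sides. Their advantages of $a_1$ over $a_2$ are
\[
5^{-t}\phi_1(z)+E_1(y)\qquad\text{and}\qquad 5^{-t}\phi_2(z)+E_2(x).
\]
Both $y$ and $-x$ are within $5^{-g}/4$ of $y^*$. So the two advantages are within $2M5^{-g}<\sigma5^{-t}$ of $5^{-t}(\phi_1(z)+c_1)$ and $5^{-t}(\phi_2(z)+c_2)$. They have strictly opposite signs, which contradicts (R1). Hence $M=0$.

Fix this $\zeta$, take $L$ and $\eta$ from Lemma~\ref{lem:affine}, and put $\eta_0=\eta/2$. By translation, every $\eta$-solution of $\Sigma_\theta$ has
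\[
P_1(a_1)-P_1(a_2)+\phi_1(y_a)=\theta
\]
for more than half of bidder 2's neutral types. An $\eta_0$-solution for the mixture is an $\eta$-solution of both $\Sigma_\theta$ and $\Sigma_{\theta'}$, so it forces $\theta=\theta'$.
\end{proof}

\section{Sample Complexity of Auctions via the Rigid Specification}\label{sec:auctions}

An ordinary auction has no labels and no table, and it lets a bidder receive any bundle. We bridge these differences in three steps, keeping two bidders and independent additive values throughout.

In a \emph{market}, each of two bidders has independent, bounded, non-negative values for finitely many items. She also has a list of \emph{options}, which are sets of items and include the empty set. Some pairs of options are \emph{compatible}, and the empty option is compatible with everything. An ordinary auction is the market in which every bundle is an option and compatible means disjoint.

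A mechanism assigns compatible options and payments, in a Borel way, to the value profiles in the support. We identify an option with its indicator vector. Fix the opponent's type, and let $x(v)$ and $u(v)$ be a bidder's option and utility. All our mechanisms are truthful, meaning that
\begin{equation}\label{eq:ic}
u(v)\geq0,\qquad u(v')\geq u(v)+(v'-v)\cdot x(v).
\end{equation}
Adding two such inequalities gives
\begin{equation}\label{eq:mon}
(x(v)-x(v'))\cdot(v-v')\geq0 .
\end{equation}
Subtracting $\inf_vu(v)$ from $u$ preserves \eqref{eq:ic} and can only raise payments, so we may assume that this infimum is zero. Let $B\geq1$ bound the sum over items of the bidder's largest possible values. Her \emph{menu} is then the price list
\[
P(x)=\sup_v\,\bigl(v\cdot x-u(v)\bigr)\in[0,B],\qquad P(\emptyset)=0 .
\]
Each type receives an option that maximizes $v\cdot x-P(x)$, and pays its price. The supremum can be taken over a countable dense set, so the menu is Borel in the opponent's type.

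\begin{defn}[Family with a Gap]
Consider markets indexed by $\theta\in[0,1]$ that are identical, except that one value distribution is translated by $\theta$. The family \emph{has a gap} if there are $r>\epsilon>0$ such that:
\begin{enumerate}
\item for each $\theta$, some mechanism has revenue at least $r$;
\item for $\theta\neq\theta'$, every mechanism has revenue at most $r-\epsilon$ under the equal mixture of the two distributions.
\end{enumerate}
\end{defn}
Only one marginal varies, so these mixtures are product distributions. All parameters below are chosen independently of $\theta$ and $\theta'$.

\paragraph{Enforcing the table.}
We encode a label as a rare set of items that have value zero. The seller has to identify this set correctly, since otherwise he either loses a large reward or leaves utility to common types. Monotonicity then carries this information over to the profiles at which both bidders have labels.

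\begin{lemma}\label{lem:labels}
Some family of markets has a gap.
\end{lemma}

\begin{proof}
Start from the specifications of Theorem~\ref{thm:rigid}, and add $6L$ to all values to make them non-negative. Let $p>0$ be small. Constants in $O(\cdot)$ may depend on the specification, but not on $p$. Each bidder has the following items of her own.
\begin{itemize}
\item An \emph{outcome item} for each $o\in O$, with value $\xi(o)$.
\item A \emph{switch} for each label $\ell$ and outcome $o$. Its value is $0$ with probability $p$, and otherwise $w_{\ell,o}=1+t_{\max}-t_\ell(o)\geq1$, where $t_{\max}$ is the largest bonus. The bidder's \emph{status} is the set of her switches with value $0$. We identify the label $\ell$ with the status $\{\ell\}\times O$.
\item A \emph{link} for each non-empty status of the opponent, and one \emph{master link}. Each link has value $0$ (low) or $K$ (high) with equal probability. Here $K-1$ bounds the sum of the largest values of her outcome items and switches.
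\end{itemize}
Each non-empty option also contains an item of its own with a constant value, called its \emph{reward}. Let $A=p^{-N}$, where $N$ is the number of switches of a bidder. The non-empty options are:
\begin{itemize}
\item $\Declare(T)$, for each status $T$ of the bidder herself. It contains the switches outside $T$. Its reward is $A+3K$ if $T=\emptyset$, and $A-p^{1-|T|}$ otherwise. Its \emph{mark} is $\emptyset$.
\item $\Play(T,o)$, for each non-empty status $T$ of the opponent and each $o\in O$. It contains the master link, link $T$, outcome item $o$, and the switches $(\ell,o)$ for all $\ell$. Its reward is $A$ and its mark is $T$.
\end{itemize}
Two non-empty options are compatible if the following two conditions hold. First, if either is $\Declare(T)$, then the other has mark $T$. Second, if bidder 1 has $\Play(\ell_2,o_1)$ and bidder 2 has $\Play(\ell_1,o_2)$, where $\ell_1,\ell_2$ are labels, then the table permits $(o_1,o_2)$ at $(\ell_1,\ell_2)$.

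For a bidder whose status is a label $\ell$, the value of $\Play(T,o)$ is
\begin{equation}\label{eq:play}
\xi(o)+t_\ell(o)+\sum_{\ell'}w_{\ell',o}+(\text{a term independent of } o).
\end{equation}
Let $V_i=A+3K+\sum_{\ell,o}w_{\ell,o}$, with bidder $i$'s switches. No option is ever worth more than $V_i$ to her.

\emph{A good mechanism.}
If the opponent's status is empty, offer every $\Declare(T)$ at its reward plus $\sum_{(\ell,o)\notin T}w_{\ell,o}$. Declaring the true status is optimal and gives utility zero.

If the opponent's status is $T\neq\emptyset$, offer every $\Play(T,o)$ at price $A-A_0+\sum_\ell w_{\ell,o}+P_i(o)$. Here $P_i$ comes from the exact solution if $T$ is a label, and is zero otherwise. The constant $A_0=O(1)$ makes all these prices at most $A$, so every type buys.

By \eqref{eq:play}, ties can be broken so that the options are always compatible. With probability $1-O(p)$ both statuses are empty and bidder $i$ pays $V_i$. Otherwise she pays at least $V_i-O(1)-p^{1-|T|}$, where $T$ is her status. Status $T$ has probability at most $p^{|T|}$, so the revenue is $V_1+V_2-O(p)$.

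\emph{Mixtures.}
Suppose a mechanism has revenue at least $V_1+V_2-2\epsilon$ under a mixture. Let $d_i$ be $V_i$ minus bidder $i$'s payment. Then $d_i\geq u_i\geq0$ everywhere, and $\E[d_1+d_2]\leq2\epsilon$.

A \emph{core} type is one whose status is a label, whose master link is high, and whose other links are low. Core types correspond to types of the specification. Draw a core type of bidder $i$ with label $\ell$, and an opponent with empty status. We claim that with probability $1-O(\epsilon)$, bidder $i$ receives $\Declare(\ell)$ and the opponent receives a non-empty option. There are two ways in which this can fail.
\begin{itemize}
\item Bidder $i$ receives a $\Play$ option, or $\Declare(T)$ with $\ell\not\subseteq T$. By \eqref{eq:ic}, all her types with empty status and all links high then have utility at least $1$ against this opponent. Those types have probability $\Omega(1)$, so such opponents have probability $O(\epsilon)$.
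\item Bidder $i$ receives $\Declare(T)$ with $T\supsetneq\ell$, or some bidder receives the empty option. Then $d_1+d_2\geq p^{-|\ell|}$. We conditioned on an event of probability $\Omega(p^{|\ell|})$, so this has conditional probability $O(\epsilon)$.
\end{itemize}
This proves the claim. When neither failure occurs, the opponent's option has mark $\ell$.

Call the core type \emph{good} if, for every pattern of link values, an opponent with empty status and that pattern receives an option marked $\ell$ with positive probability. By the claim, all but an $O(\epsilon)$ fraction of the core types of each label are good.

Fix a good core type with label $\ell$, and let $v$ be any core type of the opponent. Some type with all links low receives the master link, so by \eqref{eq:mon} and the choice of $K$, $v$ receives it too. Hence $v$ receives a $\Play$ option. For each non-empty $T\neq\ell$, some type whose high links are exactly link $T$ and the master link does not receive link $T$. By \eqref{eq:mon}, $v$ does not receive link $T$ either. So its mark is $\ell$.

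Thus two good core types always receive $\Play$ options with the correct marks, and their outcomes obey the table. By \eqref{eq:play}, the menus give an $O(\epsilon)$-solution for the mixture. For small $\epsilon$ this contradicts Theorem~\ref{thm:rigid}. Fix such an $\epsilon$, and take $p$ so small that the good mechanism earns at least $r=V_1+V_2-\epsilon$.
\end{proof}

\paragraph{Passing to downward-closed constraints.}
Call a market \emph{downward closed} if the bidders share one set of items, every subset of an option is an option, and compatible means disjoint.

\begin{lemma}\label{lem:down}
Some family of downward-closed markets has a gap.
\end{lemma}

\begin{proof}
Take the family of Lemma~\ref{lem:labels}, with its constants $r,\epsilon,B$. For each incompatible pair of options, create an item of value zero and add it to both. Pad with private items of value zero so that all non-empty options have the same size $s$. Represent each bidder's empty option by a \emph{blank} bundle of $s$ new private items. Call all these bundles \emph{full}. Two full bundles of different bidders are disjoint exactly when the original options were compatible. The new options of a bidder are the subsets of her full bundles. Let $k$ be the number of items.

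A bidder's blank items have value $A$. Each item $j$ in her other full bundles has value $A+v_j+(B+1)\sigma_j$, where $v_j$ is its old value. The $\sigma_j$ are independent, equal $+1$ and $-1$ with probability $q$ each, and are $0$ otherwise. A type is \emph{quiet} if $\sigma=0$. We choose $q$ small and then $A$ large. Constants in $O(\cdot)$ depend on neither.

\emph{A good mechanism.}
Against a quiet opponent, offer the full bundles at their old prices plus $sA$, and let quiet types make their old choices. Against any other opponent, offer only the blank bundle, at price $sA$. This is feasible and every bidder pays at least $sA$. The revenue is at least $2sA+r-O(q)$.

\emph{Mixtures.}
Take any mechanism. A bidder who receives $x$ pays at most $|x|A+O(1)$. Call a menu \emph{sound} if, for every $\sigma$, types with that $\sigma$ receive a full bundle with positive probability. An unsound menu earns at most $sA+O(1)-q^kA\leq sA$.

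In a sound menu, a quiet type receives a full bundle or a subset of the blank bundle. Indeed, suppose it receives another set $x$. Let $\sigma$ be $+1$ on $x$ and $-1$ on the bidder's other non-blank items. Some type with this $\sigma$ receives a full bundle $x'$. Then $\sigma\cdot(x'-x)\leq-1$, which contradicts \eqref{eq:mon}.

Restrict to quiet profiles. A bidder with a sound menu keeps her utility and gets the corresponding old option, which is the empty one if she had only blank items. A bidder with an unsound menu gets nothing and pays nothing. By \eqref{eq:ic} this is a mechanism for the old market. In a sound menu, a quiet type's actual payment is at most $sA$ plus its payment in this mechanism. Non-quiet profiles have probability $O(q)$, so the actual revenue is at most $2sA+r-\epsilon+O(q)$. For small $q$ a gap remains.
\end{proof}

\paragraph{Removing the constraints.}
We now give each item a rare high value, and each bidder one extra item that has many optimal prices. If a bundle is offered together with the extra item, then types with high values on that bundle effectively get a discount on the extra item. We arrange that the discounted price can be optimal only if the bundle is allowed.

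\begin{lemma}\label{lem:free}
Some family of ordinary two-bidder auctions has a gap.
\end{lemma}

\begin{proof}
Take the family of Lemma~\ref{lem:down}, with items $1,\ldots,k$, option lists $\mathcal{K}_1,\mathcal{K}_2$, and constants $r,\epsilon,B$. We choose $q$ small, then $N\geq40Bq^{-k}$, and then $W$ large. Constants in $O(\cdot)$ depend on none of these. Put $\Delta(T)=N\sum_{j\in T}3^j$.

For bidder $i$, each item $j$ is \emph{boosted} independently with probability $q$, which adds $\Delta(\{j\})$ to its value. Let $T_i$ be her boosted set. She also has an \emph{extra item}, which is worthless to her opponent. Its value $t$ has support
\[
\{W\}\cup\{W-\Delta(U)+B:\ \emptyset\neq U\in\mathcal{K}_i\}.
\]
These points are at least $N$ apart. Let $W_i$ be the smallest, and give $t$ the equal-revenue law: $w\Pr[t\geq w]=W_i$ at every support point $w$. Take $W$ so large that $W_i>N$ and $\Pr[t=W]\geq1-q$. A type is now a triple $(v,T,t)$, where $v$ is the old type.

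Let $x_i$ be the set of old items that bidder $i$ receives, and let $\psi_i$ be her payment minus $\Delta(x_i\cap T_i)$. Then
\begin{equation}\label{eq:split}
\text{revenue}\leq\E[\Delta(T_1\cup T_2)]+\E[\psi_1]+\E[\psi_2],
\end{equation}
with equality if every item of $T_1\cup T_2$ goes to a bidder for whom it is boosted. Put $\Gamma=\E[\Delta(T_1\cup T_2)]+W_1+W_2$.

Fix a menu for bidder $i$. Her utility has the form $\max\{a,\,t-b\}$. Here $a=a(v,T)\geq0$ is her best utility without the extra item, and $t-b(v,T)$ is her best utility with it. Both $a$ and $b$ vary by at most $B$ with $v$. She takes the extra item when $t$ exceeds the threshold $\vartheta=a+b$, and not when $t<\vartheta$. Therefore
\begin{equation}\label{eq:psi}
\psi_i=v\cdot x_i-a+\vartheta\cdot\mathbf{1}[\text{she takes the extra item}].
\end{equation}

\emph{A good mechanism.}
If the opponent has no boost, let the bidder buy the extra item together with any entry $x$ of her old menu, at price $W+P(x)$. If the opponent has a boost, allow only the entry $x=\emptyset$. In both cases she may also buy any item $j$ separately at price $\Delta(\{j\})$, except that bidder 2 may not buy items of $T_1$. Break ties towards buying, and let types $(v,\emptyset,W)$ make their old choice when it is offered.

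A type with $T=\emptyset$ and $t<W$ buys nothing. A bidder whose opponent has a boost receives no old items other than her own boosted ones. Hence the allocation is feasible, and \eqref{eq:split} is an equality.

If neither bidder has a boost, then $\E_t[\psi_i]$ is at least $W_i$ plus $1-q$ times her old payment. In the other cases, let $U=x\cap T_i$ maximize $\Delta$ over the offered entries $x$. Then $U\in\mathcal{K}_i$, and $\vartheta$ lies between $w-2B$ and $w$, where $w$ is the support point belonging to $U$ (for $U=\emptyset$, $w=W$). Also $a\leq B$, so \eqref{eq:psi} gives $\E_t[\psi_i]\geq W_i-3B$. The revenue is at least $\Gamma+r-O(q)$.

\emph{Mixtures.}
Take any mechanism and fix a menu for bidder $i$. If $\vartheta\leq W$, let $\vartheta^+$ be the least support point that is at least $\vartheta$, and define the slack
\[
g(v,T)=a+\vartheta^+-\vartheta=\vartheta^+-b .
\]
If $\vartheta>W$, put $g(v,T)=W_i$. By \eqref{eq:psi} and the equal-revenue property,
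\begin{equation}\label{eq:slack}
\E_t[\psi_i]\leq W_i+\E_t[v\cdot x_i]-(1-q)\,g(v,T)\leq W_i+B .
\end{equation}
Call the menu \emph{sound} if, for every $T$, we have $g(v,T)\leq N/20$ with positive probability over $v$. For an unsound menu, $\E[\psi_i]\leq W_i+B-q^kN/40\leq W_i$.

Consider a sound menu. For each $T$ there is a support point $w_T$, belonging to some $U_T\in\mathcal{K}_i$, such that
\begin{equation}\label{eq:sound}
a(v,T)\leq N/10\quad\text{and}\quad|b(v,T)-w_T|\leq N/10\qquad\text{for all } v .
\end{equation}
Let $x(v)$ be the set of old items received by the type $(v,\emptyset,W)$, and let $u(v)$ be its utility. We claim that $x=x(v)$ lies in $\mathcal{K}_i$. If this type does not take the extra item, then $a(v,x)\geq\Delta(x)$, so $x=\emptyset$. If it does, then $b(v,x)=b(v,\emptyset)-\Delta(x)$, because boosting $x$ helps no bundle more than it helps $x$. By \eqref{eq:sound}, $\Delta(U_x)$ and $\Delta(U_\emptyset)+\Delta(x)$ differ by less than $N$, so they are equal. This addition has no carries in base $3$. Hence $x\subseteq U_x$, which proves the claim.

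We now build a mechanism for the old market from the profiles in which both types have the form $(v,\emptyset,W)$. If a bidder's menu is sound and $u(v)\geq W-w_\emptyset$, give her $x(v)$ with utility $u(v)-(W-w_\emptyset)$. Otherwise she gets nothing and pays nothing. This is feasible and satisfies \eqref{eq:ic}. Let $p'(v)$ be her payment. For a sound menu we have
\begin{equation}\label{eq:compare}
v\cdot x(v)-g(v,\emptyset)\leq p'(v).
\end{equation}
To see this, suppose first that $\vartheta\leq w_\emptyset$. Then $\vartheta^+=w_\emptyset$ by \eqref{eq:sound}, and $u(v)=W-b$, so \eqref{eq:compare} is an equality. If instead $\vartheta>w_\emptyset$, then \eqref{eq:sound} gives $g(v,\emptyset)\geq N/2$ and $p'(v)\geq-N/10$, so \eqref{eq:compare} holds again.

Normalizing this mechanism as at the start of the section can only raise $p'$, and puts it in $[0,B]$. By \eqref{eq:slack} and \eqref{eq:compare}, a sound menu then has $\E[\psi_i]\leq W_i+\E[p']+O(q)$. An unsound menu obeys the same bound. Opponents not of the form $(v,\emptyset,W)$ have probability $O(q)$, and \eqref{eq:slack} applies against them. So by \eqref{eq:split} the revenue is at most $\Gamma+r-\epsilon+O(q)$. For small $q$ a gap remains.
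\end{proof}

It remains to show that finitely many samples never reveal the translation exactly.

\begin{theorem}[Main Theorem]\label{thm:main}
There are constants $k_0$ and $r>\epsilon_0>0$, and product distributions $D_\theta$, $\theta\in[0,1]$, for two additive bidders and $k_0$ items with values in $[0,1]$, that differ only by a translation of one marginal and satisfy the following.
\begin{enumerate}
\item $\OPT(D_\theta)\geq r$ for every $\theta$.
\item For all $\theta\neq\theta'$ and all $h\in H$,
\[
\tfrac12\Rev_{D_\theta}(h)+\tfrac12\Rev_{D_{\theta'}}(h)\leq r-\epsilon_0 .
\]
\item For every learner and almost every $\theta$, with probability one over the samples from $D_\theta$ and the seed,
\[
\Rev_{D_\theta}(h_S)\leq r-\epsilon_0\qquad\text{for every sample size } m .
\]
\end{enumerate}
In particular, \eqref{eq:infinite} holds.
\end{theorem}

\begin{proof}
Scale the values of Lemma~\ref{lem:free} into $[0,1]$. Every $h\in H$ restricts to a mechanism on the support of a mixture, which gives the second part.

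For the first part, extend the good mechanism from the support of $D_\theta$ to all bids. A bidder whose opponent bids outside the support gets nothing and pays nothing. Otherwise she gets a favorite entry of her menu, with the original choice if her own bid is in the support. This is feasible and truthful.

For the third part, fix $m\geq1$ and draw $\theta$ uniformly from $[0,1]$. The sample and the seed are functions of $\theta+Y_1,\ldots,\theta+Y_m$ and of further randomness $\omega$. Here $Y_1,\ldots,Y_m\sim\mu$, $\theta$ and $\omega$ are all independent. Let $\mathcal{W}$ be the event that $\Rev_{D_\theta}(h_S)>r-\epsilon_0$. By the second part, two points of $\mathcal{W}$ with the same sample and seed have the same $\theta$.

Let $\mathcal{E}_t$ be the event that $Y_1,\ldots,Y_m$ all have the same $t$-th digit. These events are independent and have probability $2^{1-m}$, so almost surely infinitely many occur. On $\mathcal{E}_t$, let $\Phi_t$ flip that digit in every $Y_l$ and move $\theta$ by $\pm5^{-t}$, so that every $\theta+Y_l$ is unchanged. This map preserves the product of Lebesgue measure in $\theta$ with the law of $(Y_1,\ldots,Y_m,\omega)$.

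The sets $\Phi_t(\mathcal{W}\cap\mathcal{E}_t)$ are pairwise disjoint. Indeed, a common point of two of them would come from two points of $\mathcal{W}$ with the same sample and seed but different values of $\theta$. All these sets lie in the region $\theta\in[-1,2]$, so
\[
\E\Bigl[\mathbf{1}_{\mathcal{W}}\sum_{t}\mathbf{1}_{\mathcal{E}_t}\Bigr]=\sum_t\Pr[\mathcal{W}\cap\mathcal{E}_t]\leq3 .
\]
Hence $\Pr[\mathcal{W}]=0$. A union over $m$ and Fubini's theorem give the third part. Adding bidders and items with value zero gives \eqref{eq:infinite}.
\end{proof}

\paragraph{Finitely supported distributions.}
The sample complexity remains infinite if the learner is promised that $D$ has finite support, with no bound on its size. Fix a learner and $m$, and take $\theta$ as in the third part of Theorem~\ref{thm:main}. Draw $N$ points from each marginal of $D_\theta$, and let $D'$ be the product of the empirical marginals. Every fixed auction has $\E[\Rev_{D'}(h)]=\Rev_{D_\theta}(h)$, so $\E[\OPT(D')]\geq r$.

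Now draw $m$ training profiles and one evaluation profile from $D'$. With probability $1-O(k_0m^2/N)$ no draw is reused, and in that case the $m+1$ profiles are independent samples from $D_\theta$. Hence $\E[\Rev_{D'}(h_S)]\leq r-\epsilon_0+o(1)$ as $N\to\infty$. So for every $\epsilon<\epsilon_0$, the learner's expected loss exceeds $\epsilon$ on some finitely supported product distribution.

\paragraph{Complexity measures.}
The usual way to learn auctions is to find a near-optimal class of low complexity. Theorem~\ref{thm:main} shows that $H$ has no such subclass. Suppose $H'\subseteq H$ contains an $\epsilon_0/2$-optimal auction for every $D_\theta$. By the second part, $H'$ is uncountable. By the third part, it has infinite pseudo-dimension.

Syrgkanis \cite{Syrgkanis} shows that, for rewards in $[0,1]$, empirical maximization has expected error $O(\sqrt{\log\hat\tau(2m)/m})$. Here the split-sample growth rate $\hat\tau(2m)$ is the largest number of distinct outputs on the half-size subsets of a sample of size $2m$. Our revenues lie in $[0,k_0]$. So every measurable empirical maximizer for $H'$ has $\hat\tau(2m)=2^{\Omega(m)}$, which matches the trivial bound $\binom{2m}{m}$ up to the constant in the exponent.

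\paragraph{Comparison with \cite{GW} and \cite{BCD}.}
Let $\bar D_\theta=\frac12(D_0+D_\theta)$. As $\theta\downarrow0$, these product distributions converge to $D_0$ in Prokhorov distance. The one marginal that varies is atomless, so it also converges in Kolmogorov distance. Yet $\OPT(\bar D_\theta)\leq\OPT(D_0)-\epsilon_0$. Optimal deterministic truthful revenue is therefore discontinuous, unlike the Bayesian optimum in \cite{BCD}.

The support of the varying marginal of $D_0$ has Lebesgue measure zero. By Fubini, for almost every $\theta$ the translated marginal gives this support probability zero. Take the good auction for $D_0$. Before running it, lower the bid in that coordinate by the amount of the translation (but not below zero) whenever the bid lies outside this support. The result is deterministic and individually rational, no misreport gains more than $\theta$, and its revenue on $\bar D_\theta$ is at least $r$.

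Gonczarowski and Weinberg \cite[Open Problems 2 and 3]{GW} ask whether approximate dominant-strategy truthfulness can be made exact at a revenue loss that is polynomially small in the incentive error. Their formulation allows lotteries. For deterministic and universally truthful auctions the answer is negative in a strong sense: the loss need not tend to zero at all, even with two bidders, a fixed number of items and a known product distribution.

\begin{thebibliography}{99}
\small
\bibitem{BBHM} M.-F. Balcan, A. Blum, J. Hartline and Y. Mansour. Reducing mechanism design to algorithm design via machine learning. \emph{J. Comput. Syst. Sci.}, 2008.
\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. Syst. Sci.}, 1993.
\bibitem{BCD} J. Brustle, Y. Cai and C. Daskalakis. Multi-item mechanisms without item-independence: learnability via robustness. \emph{EC}, 2020. arXiv:1911.02146.
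\bibitem{CD} Y. Cai and C. Daskalakis. Learning multi-item auctions with (or without) samples. \emph{FOCS}, 2017.
\bibitem{CR} R. Cole and T. Roughgarden. The sample complexity of revenue maximization. \emph{STOC}, 2014.
\bibitem{DHP} N. Devanur, Z. Huang and C.-A. Psomas. The sample complexity of auctions with side information. \emph{STOC}, 2016.
\bibitem{DHN} S. Dughmi, L. Han and N. Nisan. Sampling and representation complexity of revenue maximization. \emph{WINE}, 2014.
\bibitem{EKR} F. Erg\"un, S. R. Kumar and R. Rubinfeld. Checking approximate computations of polynomials and functional equations. \emph{SIAM J. Comput.}, 2001.
\bibitem{GW} Y. Gonczarowski and S. M. Weinberg. The sample complexity of up-to-$\varepsilon$ multi-dimensional revenue maximization. \emph{J. ACM}, 2021. arXiv:1808.02458.
\bibitem{GHTZ} C. Guo, Z. Huang, Z. G. Tang and X. Zhang. Generalizing complex hypotheses on product distributions: auctions, prophet inequalities, and Pandora's problem. \emph{COLT}, 2021. arXiv:1911.11936.
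\bibitem{GHZ} C. Guo, Z. Huang and X. Zhang. Settling the sample complexity of single-parameter revenue maximization. \emph{STOC}, 2019.
\bibitem{HKMV} S. Hanneke, A. Kalavasis, S. Moran and G. Velegkas. On the learning curves of revenue maximization. arX
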